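\documentclass[10pt,oneside,a4paper]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\RHom}{\mathrm{RHom}}
\newcommand{\HH}{\mathrm{HH}}
\newcommand{\HP}{\mathrm{HP}}
\newcommand{\HC}{\mathrm{HC}}
\newcommand{\SH}{\mathrm{SH}}
\newcommand{\NS}{\mathrm{NS}}
\newcommand{\Def}{\mathrm{Def}}
\newcommand{\Spf}{\operatorname{Spf}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\td}{\mathrm{td}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Qch}{\mathsf{Qch}}
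\newcommand{\Perf}{\mathsf{Perf}}
\newcommand{\lra}{\longrightarrow}
\newcommand{\aaa}{\mathcal{A}}
\newcommand{\ccc}{\mathcal{C}}
\newcommand{\ooo}{\mathcal{O}}
\newcommand{\LLL}{\mathcal{L}}
\newcommand{\BBB}{\mathfrak{b}}
\newcommand{\GGG}{\mathfrak{g}}
\newcommand{\MMM}{\mathfrak{m}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\tH}{\widetilde{H}}
\newcommand{\tv}{\tilde{v}}

\title{Algebraic quantizations of hyperk\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
For a smooth projective variety $X$, we prove that a formal deformation of the abelian category $\Qch(X)$ comes from a smooth and proper dg category as soon as a finite chain of line bundles with sufficiently ample differences lifts to it. If $X$ is hyperk\"ahler of Picard number at least three, we deduce that the algebraic deformations of $\Qch(X)$ are Zariski dense among all deformations. In every deformation type with $b_2\geq 4$, this produces $(b_2-3)$-dimensional families of smooth and proper Calabi--Yau categories whose very general member is not the twisted derived category of a smooth projective variety.
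\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Kontsevich \cite{K} explained that a Poisson bracket on an algebraic variety should be quantized by an algebroid prestack (see also \cite{Y}). Lowen \cite{L1} proved that on a quasi-compact separated scheme $X$, algebroid prestacks account for all infinitesimal flat deformations of the abelian category $\Qch(X)$ in the sense of \cite{LV1}. For a smooth projective variety over $\C$, the first order deformations are classified by
\begin{equation}\label{hkr}
\HH^2(X)=H^0(X,\wedge^2T_X)\oplus H^1(X,T_X)\oplus H^2(X,\ooo_X),
\end{equation}
and the first component is the Poisson bracket.

These results are formal in the deformation parameter. To obtain noncommutative varieties from them, one has to be able to give the parameter a nonzero value. The relevant notion is the following.

\begin{definition}
Let $(R,\MMM)$ be a complete local noetherian $\C$-algebra with residue field $\C$, and let $(\aaa_k)$ be a compatible system of algebroid deformations of $X$ over the rings $R/\MMM^k$. It is \emph{algebraizable} if there is a smooth and proper dg category $\ccc$ over $R$ with compatible Morita equivalences $\ccc\otimes_RR/\MMM^k\cong\Perf(\aaa_k)$.
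\end{definition}

The usual way to algebraize is Grothendieck's: one lifts an ample line bundle and its powers. For noncommutative deformations this is developed in \cite{K,DL,VdB}, and it applies whenever $H^2(X,\ooo_X)=0$. It does not apply to the quantization of a symplectic form. Indeed, let $X$ be hyperk\"ahler, with Beauville--Bogomolov form $q$. If the bracket in \eqref{hkr} is nonzero, the obstruction against lifting a line bundle of class $\lambda$ is a quadratic function of $\lambda$, with leading term a nonzero multiple of $q(\lambda)$ (Proposition \ref{vector}). So at most two powers of an ample line bundle lift, even to first order.

\medskip

In this paper we show that hyperk\"ahler manifolds nevertheless have many algebraic quantizations. The first step is to replace the powers of one line bundle by something more flexible. The following is contained in Theorem \ref{algebraize}.

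\begin{theorem}\label{main1}
Let $X$ be a smooth complex projective variety of dimension $d$. There is an ample line bundle $H_0$ with the following property. If $L_0,\dots,L_{2d}$ are line bundles such that all $L_i\otimes L_{i+1}^{-1}\otimes H_0^{-1}$ are nef, then every formal deformation of $\Qch(X)$ to which the $L_i$ lift is algebraizable.
\end{theorem}

Such a \emph{chain} need not lie on a line in the N\'eron--Severi group. We can put it on a hyperbola $q(\lambda)=-c$, and a quadratic obstruction can vanish along a whole hyperbola. This leads to our main result, which is contained in Theorem \ref{theorem}. We write $\Def(X)$ for the formal moduli space of $\Qch(X)$. For $X$ hyperk\"ahler it is smooth of dimension $b_2(X)$.

\begin{theorem}\label{main2}
Let $X$ be a projective hyperk\"ahler manifold of dimension $2n$ and Picard number at least $3$. Then $\Def(X)$ contains a Zariski dense collection of smooth formal subschemes $Z$ of dimension $b_2(X)-3$ with the following properties.
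\begin{enumerate}
\item The deformation over $Z$ is algebraizable. It is the completion, at a point $0$, of a smooth and proper family of $2n$-Calabi--Yau dg categories over a smooth algebraic variety $S$.
\item The general tangent vector of $Z$ has nonzero Poisson bracket.
\item The fibre over a very general point of $S$ is not equivalent to $\Perf(Y,\gamma)$ for any smooth projective variety $Y$ and any $\gamma\in\mathrm{Br}(Y)$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{main3}
Every deformation type of hyperk\"ahler manifolds with $b_2\geq4$ contains a projective $X$ for which the conclusions of Theorem \ref{main2} hold.
\end{corollary}

The proof uses no classification of hyperk\"ahler manifolds. For O'Grady's types in dimensions six and ten it gives families of noncommutative varieties with $5$ and $21$ moduli respectively.

Let us indicate why $Z$ is so large. It is the locus where $4n+1$ line bundles lift, so it is cut out by $4n+1$ equations, and we have to show that three of them suffice to all orders. The Chern characters of any $2n+2$ line bundles on the hyperbola are linearly dependent. The Calabi--Yau trace turns this into a linear relation between the $n$-th powers of their obstruction maps, and that relation forces the obstruction maps to span a module of rank three. For part (3), we choose the hyperbola so that a certain ternary quadratic form is anisotropic over $\Q$. The general fibre then has no autoequivalence that behaves like tensoring with an ample line bundle.

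\medskip

The closest earlier work is in dimension two. Noncommutative K3 surfaces occur inside the derived categories of cubic fourfolds \cite{Ku}. Further families of them, and the noncommutative abelian surfaces of Bayer, Perry, Pertusi and Zhao, have been constructed by deformation; see \cite[Examples 5.9 and 5.10]{BMS} and \cite[Example 3.20]{P}. Symmetric powers of such categories give some examples in higher dimension. We know of no earlier construction for O'Grady's types or for an arbitrary deformation type. The use of anisotropy to rule out twisted varieties is modelled on \cite{H2}. The first order theory of line bundles which we use is due to Beckmann \cite{B} and Markman \cite{Ma}, building on Taelman \cite{Ta}.

We do not classify all algebraizable deformations of $\Qch(X)$. Remark \ref{open} describes what is left open.

\section{Chains of line bundles and algebraization}

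\subsection{Introduction}

In this section $X$ is a smooth complex projective variety of dimension $d$. Artin rings are local $\C$-algebras with residue field $\C$. Tensor products of complexes are derived, and equivalences of dg categories are understood in the Morita sense. A dg category is \emph{proper} if its $\Hom$-complexes are perfect over the ground ring, and \emph{smooth} if its diagonal bimodule is perfect.

In \S\ref{pardef} we recall the deformation theory that we need. In \S\ref{parchain} we show that a chain of line bundles gives a long partial resolution of the diagonal. For the powers of one ample line bundle this kind of argument is classical (compare \cite{O}). Our point is that a single bound $H_0$ works for all chains. In \S\ref{paralg} we lift the resolution to a formal deformation.

\subsection{Deformations of $\Qch(X)$}\label{pardef}

By \cite{L1}, a flat deformation of $\Qch(X)$ over an Artin ring $(A,\MMM)$ is of the form $\Qch(\aaa)$ for an algebroid prestack $\aaa$. Let $D(\aaa)$ be its derived category, $\Perf(\aaa)$ the compact objects, and $\iota_*:D(X)\lra D(\aaa)$ the natural functor. A \emph{lift} of a line bundle $L$ is an $A$-flat object $\LLL$ with $\C\otimes_A\LLL\cong L$. We use the following facts.
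\begin{enumerate}
\item[(D1)] The extensions of $\Qch(\aaa)$ to $A[\varepsilon]/(\varepsilon^2)$ are classified by the second Hochschild cohomology of $\Qch(\aaa)$ over $A$. Hochschild cohomology can be computed on the dg category $\BBB$ spanned by any set of compact generators of $D(\aaa)$ \cite{LV2}.
\item[(D2)] The object $\LLL$ lifts to the extension with class $\xi$ if and only if the induced element $\xi_{\LLL}\in\Ext^2(\LLL,\LLL)$ vanishes. This is \cite[Theorem 1.1]{L2}, applied to the underlying $\C$-linear category.
\item[(D3)] If $A=\C$ and the objects of $\BBB$ lift, the resulting first order deformation of $\BBB$ has class $\xi$ \cite[\S4]{L2}.
\end{enumerate}

The next statement is standard (compare \cite{LV3}).

\begin{proposition}\label{generators}
Suppose the line bundles $L_0,\dots,L_m$ generate $D(X)$ and have lifts $\LLL_i$ to $\aaa$. Then the $\LLL_i$ are compact generators of $D(\aaa)$. The dg category they span is proper over $A$, and its formation commutes with change of the Artin ring.
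\end{proposition}

\begin{proof}
We have $\RHom(\LLL_i,\iota_*F)=\RHom_X(L_i,F)$. A complex $M$ has the finite filtration $\MMM^jM$, which is compatible with direct sums and has graded pieces in the image of $\iota_*$. Hence $\LLL_i$ is compact. The localizing subcategory generated by the $\LLL_i$ contains $\C\otimes_A\LLL_i=\iota_*L_i$, hence the image of $\iota_*$, hence everything. By compactness,
$$\RHom(\LLL_i,\LLL_j)\otimes_AA'=\RHom(\LLL_i,\LLL_j\otimes_AA'),$$
which gives base change. Taking $A'=\C$ shows that these complexes are perfect over $A$.
\end{proof}

\subsection{Chains}\label{parchain}

Fix a very ample line bundle $H$ and a resolution
\begin{equation}\label{resolution}
\cdots\lra E_1\lra E_0\lra I_\Delta\lra0
\end{equation}
of the ideal of the diagonal in $X\times X$, where $E_j$ is a finite sum of copies of $H^{-p_j}\boxtimes H^{-p_j}$. Choose $p\geq\max(d,p_0,\dots,p_{2d})$. We call a coherent sheaf $F$ \emph{positive} if
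$$H^j(X,F\otimes H^{-p}\otimes M)=0\quad\text{for all $j>0$ and all nef line bundles $M$.}$$
Positivity is preserved by tensoring with a nef line bundle. By Fujita's vanishing theorem \cite[Theorem 1.4.35]{La}, $H^a$ is positive for some $a>0$. We put $H_0=H^{a+p}$.

\begin{definition}
A \emph{chain} is a sequence of line bundles $L_0,\dots,L_{2d}$ such that all $L_i\otimes L_{i+1}^{-1}\otimes H_0^{-1}$ are nef.
\end{definition}

\begin{proposition}\label{syzygy}
A positive sheaf $F$ is globally generated and has no higher cohomology. If $F'$ is the kernel of $H^0(F)\otimes\ooo_X\lra F$, then $F'\otimes H_0$ is positive.
\end{proposition}

\begin{proof}
Since $p\geq d$, the sheaf $F$ is $0$-regular with respect to $H$, which gives the first statement. For the second, we must show that $F'\otimes G$ has no higher cohomology when $G=H^a\otimes M$ with $M$ nef. Note that $G$ is positive.

The sheaf $\ooo_\Delta$ is flat over the first factor. So $R\Gamma(F'\otimes G)$ and $R\Gamma((F\boxtimes G)\otimes I_\Delta)$ are both the fibre of
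$$R\Gamma(F)\otimes R\Gamma(G)\lra R\Gamma(F\otimes G),$$
and \eqref{resolution} stays exact after tensoring with $F\boxtimes G$. By the K\"unneth formula, $(F\boxtimes G)\otimes E_j$ has no higher cohomology for $j\leq2d$. As $X\times X$ has dimension $2d$, neither does $(F\boxtimes G)\otimes I_\Delta$.
\end{proof}

For a chain $L_0,\dots,L_{2d}$, consider the Fourier--Mukai functors
\begin{equation}\label{cones}
\Theta_i(F)=\mathrm{Cone}\big(\RHom(L_i,F)\otimes L_i\lra F\big).
\end{equation}
Let $Q_0\in\Perf(X\times X)$ be the kernel of $\Theta_{2d}\circ\dots\circ\Theta_0$. There is a triangle
\begin{equation}\label{triangle}
P_0\lra\ooo_\Delta\lra Q_0
\end{equation}
in which $P_0$ is a finite iterated extension of shifts of the objects $L_i^{-1}\boxtimes L_j$.

\begin{proposition}\label{chain}
We have $\Hom(\ooo_\Delta,Q_0)=0$. In particular, a chain generates $D(X)$.
\end{proposition}

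\begin{proof}
Let $F_0=\ooo_x$ for a closed point $x$. Then $F_0\otimes L_0^{-1}$ is positive. If $F_i$ is a sheaf with $F_i\otimes L_i^{-1}$ positive, Proposition \ref{syzygy} gives $\Theta_i(F_i)=F_{i+1}[1]$ for a sheaf $F_{i+1}$, and $F_{i+1}\otimes L_{i+1}^{-1}$ is positive when $i<2d$. So the derived restriction of $Q_0$ to every $\{x\}\times X$ lies in degree $-2d-1$. By Nakayama's lemma, $Q_0$ lies in degrees $\leq-2d-1$. The vanishing follows, since $\Ext^j$ between coherent sheaves on $X\times X$ is zero for $j>2d$. Hence $\ooo_\Delta$ is a summand of $P_0$, and the $L_i$ generate.
\end{proof}

\subsection{Algebraization}\label{paralg}

\begin{theorem}\label{algebraize}
Let $(\aaa_k)$ be a formal deformation of $X$ over $(R,\MMM)$, and suppose that the members of a chain have compatible lifts to the $\aaa_k$. Then $(\aaa_k)$ is algebraizable, by a dg category whose objects reduce to these lifts.
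\end{theorem}

\begin{proof}
By Propositions \ref{chain} and \ref{generators}, the lifts span proper dg categories $\BBB_k$ over $R/\MMM^k$. These are compatible with base change and equivalent to $\Perf(\aaa_k)$. A perfect complex over $R$ is the same as a compatible system of perfect complexes over the $R/\MMM^k$. Hence $\BBB=\operatorname{holim}\BBB_k$ is proper over $R$, and $\BBB\otimes_RR/\MMM^k\cong\BBB_k$. It remains to prove that $\BBB$ is smooth.

Formula \eqref{cones} makes sense in $\BBB$, and gives a triangle of bimodules $P\lra\BBB\lra Q$ lifting \eqref{triangle}. Since $\BBB$ is proper, $P$ is a perfect bimodule and the values of $Q$ are perfect over $R$. Therefore
$$\RHom_{\BBB^e}(\BBB,Q)=\operatorname{holim}_k\RHom_{\BBB^e}(\BBB,Q\otimes_RR/\MMM^k).$$
Each complex on the right is a finite extension of copies of $\RHom(\ooo_\Delta,Q_0)$. So its cohomology is finite dimensional, and its $H^0$ vanishes by Proposition \ref{chain}. There is no $\lim^1$ term, whence $\Hom_{\BBB^e}(\BBB,Q)=0$. Thus the diagonal bimodule is a summand of $P$.
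\end{proof}

\section{Quantizations of hyperk\"ahler manifolds}

From now on $X$ is a projective hyperk\"ahler (that is, irreducible holomorphic symplectic) manifold of dimension $2n$, with symplectic form $\sigma$. We put $b=b_2(X)$ and assume $b\geq4$. Since $\HH^1(X)=0$, the deformations of $\Qch(X)$ are pro-represented by a formal scheme $\Def(X)$. Its tangent space $\HH^2(X)$ has dimension $b$.

In \S\ref{parllv} we describe the first order obstructions of line bundles, and in \S\ref{parhyp} we construct the chains. Section \S\ref{parhh} contains the facts about Hochschild homology that we need. In \S\ref{parlift} we lift the chains to all orders, and in \S\ref{parnc} we show that the generic fibre is not commutative. The main theorem is assembled in \S\ref{parmain}.

\subsection{The extended Mukai lattice}\label{parllv}

We recall some results of Looijenga--Lunts \cite{LL} and Verbitsky \cite{V}, following \cite{Ta}. Put
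$$\tH=\Q\alpha\oplus H^2(X,\Q)\oplus\Q\beta.$$
Extend the bilinear form $\langle-,-\rangle$ of $q$ so that $\alpha$ and $\beta$ are isotropic and orthogonal to $H^2$, with $\langle\alpha,\beta\rangle=-1$. Let $\GGG=\so(\tH)=\wedge^2\tH$, where $(x\wedge y)z=\langle y,z\rangle x-\langle x,z\rangle y$. Then $\GGG$ acts on $H^*(X,\Q)$, with the following properties.
\begin{itemize}
\item For $\lambda\in H^2$, the element $\beta\wedge\lambda$ acts by cup product with $\lambda$. The dual Lefschetz operators lie in $\alpha\wedge H^2$.
\item The subalgebra $\so(H^2)$ acts by derivations and kills the Chern classes of $X$. A multiple of $\sigma\wedge\bar\sigma$ acts on $H^{i,j}$ by $i-j$.
\item On the even cohomology $H^{\mathrm{ev}}$, the Mukai pairing $\int x^\vee y$ is invariant. Here $x^\vee=(-1)^kx$ for $x\in H^{2k}$.
\item The subalgebra $\SH$ generated by $H^2$ is the module of harmonic tensors in $\mathrm{Sym}^n\tH$. It is absolutely irreducible and occurs once.
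\end{itemize}

We identify $\HH_k(X)$ with $\bigoplus_{i-j=k}H^{i,j}$ by the Hochschild--Kostant--Rosenberg map twisted by $\sqrt{\td}$. The Chern character of $E$ in $\HH_0(X)$ then becomes the Mukai vector $v(E)=\ch(E)\sqrt{\td}$. Kernels act by their cohomological Fourier--Mukai transforms \cite{MS}, and the cap product becomes contraction \cite{CRV}. The group $\HH^2(X)$ acts faithfully, with image $\bar\sigma\wedge\tH^{1,1}$, where $\tH^{1,1}=\C\alpha\oplus H^{1,1}\oplus\C\beta$ \cite{Ta}. We use this to identify
$$\HH^2(X)=\tH^{1,1}.$$
The three summands correspond to those of \eqref{hkr}. In particular, the Poisson bracket is given by the coefficient of $\alpha$.

The following is a special case of results in \cite{B,Ma}. We include the short proof.

\begin{proposition}\label{vector}
There is a rational number $r\neq0$ such that, for a line bundle $L$ of class $\lambda$, the kernel of $\HH^2(X)\lra\Ext^2(L,L)\cong\C$ is the hyperplane orthogonal to
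$$\tv(L)=\alpha+\lambda+\big(r+\tfrac12q(\lambda)\big)\beta.$$
\end{proposition}

\begin{proof}
The annihilator of $\sqrt{\td}$ in $\GGG$ contains $\so(H^2)$, and is a module over it. So it is the sum of $\so(H^2)$, a subspace of $\Q\,\alpha\wedge\beta$, and $H^2\wedge W$ for a subspace $W\subset\Q\alpha\oplus\Q\beta$. Clearly $\beta\notin W$. The annihilator of $\sqrt{\td}$ in $\HH^2(X)$ is thus $H^{1,1}\oplus W_\C$.

For any object $E$, the class $\xi\cap v(E)$ is the image of $\xi_E$ under $\Ext^2(E,E)\lra\HH_{-2}(X)$. So this annihilator contains the kernel for $\ooo_X$, which has codimension at most one. It follows that $W=\Q(\alpha-r\beta)$ for some $r\in\Q$, and that the kernel for $\ooo_X$ is $(\alpha+r\beta)^\perp$. If $r=0$, a dual Lefschetz operator would kill the top degree component of $\sqrt{\td}$. This is impossible, since $\int\sqrt{\td}>0$ \cite{HS}.

Finally, $\exp(\beta\wedge\lambda)$ sends $v(\ooo_X)$ to $v(L)$ and $\alpha+r\beta$ to $\tv(L)$, and it fixes $\bar\sigma$. So the annihilator of $v(L)$ in $\HH^2(X)$ is $\tv(L)^\perp$. It contains the kernel for $L$, hence equals it.
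\end{proof}

\subsection{Chains on a hyperbola}\label{parhyp}

We call a two-dimensional subspace $\Pi\subset\NS(X)_\Q$ \emph{admissible} if it contains an ample class and $q|_\Pi$ is anisotropic. Such a plane has signature $(1,1)$.

\begin{proposition}\label{planes}
If $X$ has Picard number at least $3$, it has an admissible plane. Every deformation type with $b_2\geq4$ contains a projective manifold with an admissible plane.
\end{proposition}

\begin{proof}
A nondegenerate rational form of rank at least two takes values in more than one square class on any nonempty open cone. This follows from weak approximation at a prime where the form is isotropic. Hence, given $h$ with $q(h)>0$, there is $\lambda\perp h$ with $q(\lambda)<0$ and with $-q(h)q(\lambda)$ not a square. Then $h$ and $\lambda$ span an anisotropic plane $\Pi$.

In the first case, take $h$ ample and $\lambda\in\NS(X)$. In the second case, take both in $H^2(X,\Q)$. By surjectivity of the period map, a very general period point in $\Pi^\perp$ gives a manifold with $\NS_\Q=\Pi$. It is projective by Huybrechts' criterion \cite{H1}.
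\end{proof}

Fix an admissible plane $\Pi$. For $c\in\Q_{>0}$ and $\mu\in\Pi\cap\NS(X)$ we put
$$e_c=\alpha+(r-\tfrac c2)\beta,\qquad N_{c,\mu}=\exp(\beta\wedge\mu)(\Q e_c\oplus\Pi)\subset\tH.$$

\begin{definition}
A chain $L_0,\dots,L_{4n}$ is \emph{hyperbolic of type $(c,\mu)$} if its classes are $\mu+\lambda_i$ with $\lambda_i\in\Pi$ and $q(\lambda_i)=-c$, and $N_{c,\mu}$ is anisotropic.
\end{definition}

\begin{proposition}\label{existence}
There are infinitely many $c$ such that, for every $\mu$, there is a hyperbolic chain of type $(c,\mu)$.
\end{proposition}

\begin{proof}
Tensoring with a line bundle, we may assume $\mu=0$. Let $\delta=-\mathrm{disc}(\Pi)$, which is not a square. Choose $\lambda\in\Pi$ such that $\lambda^\perp\cap\Pi$ contains an ample class. Put $c_0=-q(\lambda)>0$ and $\rho=2r/c_0$. The possible $\lambda$ form an open cone, so as in the previous proof we may assume that $\rho\delta$ is not a square. In suitable coordinates, $q|_\Pi=-c_0(x^2-\delta y^2)$.

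The hyperbola $q=-c_0$ has a rational point, so its rational points are dense. Its tangent direction at $\lambda$ is ample. We can therefore find rational points $z_0,\dots,z_{4n}$ on it, close to $\lambda$, with all $z_i-z_{i+1}$ ample. Let $D$ be a positive integer with all $Dz_i$ integral. For every large multiple $s$ of $D$, the classes $sz_i$ define a chain on the hyperbola $q=-c$, where $c=s^2c_0$.

We have $q(e_c)=c-2r$. Since $\Pi$ is anisotropic, $\Q e_c\oplus\Pi$ is isotropic precisely when
\begin{equation}\label{norm}
x^2-\delta y^2=s^2-\rho
\end{equation}
has a rational solution. Neither $\delta$ nor $\rho\delta$ is a square. So there is an odd prime $\ell$, at which $D$, $\rho$ and $\delta$ are units, such that $\rho$ is a square modulo $\ell$ and $\delta$ is not. For infinitely many multiples $s$ of $D$, the right hand side of \eqref{norm} has $\ell$-adic valuation one. A nonzero value of the left hand side has even valuation. This finishes the proof.
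\end{proof}

For a hyperbolic chain we write $N=N_{c,\mu}$ and $T=N^\perp$, so that $\tH=N\oplus T$. The space $T_\C$ contains $\sigma$ and $\bar\sigma$, and $T^{1,1}=T_\C\cap\tH^{1,1}$ has dimension $b-3$.

\begin{proposition}\label{relations}
Let $L_0,\dots,L_{4n}$ be a hyperbolic chain.
\begin{enumerate}
\item The $\tv(L_i)$ span $N$, and define distinct points of a smooth conic in $\mathbb{P}(N_\C)$.
\item For every set $I$ of $2n+2$ indices there is a relation $\sum_{i\in I}c_iv(L_i)=0$ with all $c_i\in\R$ nonzero.
\item There is a real linear combination $w$ of the $[L_i]$ with $v(w)\in\SH_\R$ and $\chi(w,w)<0$.
\end{enumerate}
\end{proposition}

\begin{proof}
We have $\tv(L_i)=\exp(\beta\wedge\mu)(e_c+\lambda_i)$, and the vectors $e_c+\lambda_i$ lie on the conic $\{ye_c+\lambda\mid q(\lambda)=-cy^2\}$. This proves (1).

Every isotropic $\nu\in H^2(X,\C)$ satisfies
$$\nu^{n+1}=0,\qquad \nu^n\sqrt{\td}=\nu^n.$$
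Indeed, for $\nu=\sigma$ this holds for reasons of Hodge type. The group $\mathrm{Spin}(H^2(X,\C))$ acts by ring automorphisms which fix $\sqrt{\td}$, and it is transitive on nonzero isotropic vectors.

Choose an isotropic basis $\nu_+,\nu_-$ of $\Pi_\R$ with $2\langle\nu_+,\nu_-\rangle=-c$. Then $\lambda_i=x_i\nu_++x_i^{-1}\nu_-$ for distinct $x_i\in\R^*$. Expanding the exponential gives
$$v(L_i)=e^\mu\sum_{k=-n}^nx_i^k\,a_k,\qquad a_{\pm n}=\nu_\pm^n/n!,$$
with classes $a_k$ independent of $i$. Any $2n+1$ of the vectors $(x_i^k)_{|k|\leq n}$ form a basis of $\R^{2n+1}$. This proves (2). It also shows that, for either sign, there is a $w$ with $v(w)=e^\mu(\nu_+^n\pm\nu_-^n)$. Then
$$\chi(w,w)=\pm2(-1)^n\int\nu_+^n\nu_-^n.$$
The integral is nonzero by the Fujiki relation, so one of the two signs gives (3).
\end{proof}

\subsection{Hochschild homology of a deformation}\label{parhh}

We use Kaledin's degeneration theorem in the following form \cite[Theorem 1.3]{M}. If $\ccc$ is smooth and proper over a commutative $\Q$-algebra $A$, then the modules $\HH_i(\ccc/A)$ are finitely generated projective, and the Hodge-to-de Rham spectral sequence degenerates.

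\begin{proposition}\label{hochschild}
Let $A$ be $\C[t]/(t^k)$ or $\C[[t]]$, and let $\ccc$ be smooth and proper over $A$ with closed fibre $\Perf(X)$.
\begin{enumerate}
\item The Serre functor of $\ccc$ is $[2n]$. The modules $\HH_*(\ccc/A)$ and $\HH^*(\ccc/A)$ are free and commute with base change.
\item If the restriction of $z\in K_0(\ccc)\otimes\R$ to $X$ has Mukai vector zero, then $\ch(z)=0$ in $\HH_0(\ccc/A)$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) The statement on $\HH_*$ follows from the theorem just quoted. Let $\ccc^*$ be the $A$-dual of the diagonal bimodule. The complex $\RHom_{\ccc^e}(\ccc,\ccc^*)$ is the $A$-dual of the Hochschild chain complex, so it has free cohomology. Hence the isomorphism $\ccc[2n]\lra\ccc^*$ on the closed fibre lifts, and the lift is invertible by Nakayama's lemma. We obtain
\begin{equation}\label{duality}
\HH^j(\ccc/A)\cong\HH_{j-2n}(\ccc/A)^\vee.
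\end{equation}

(2) It suffices to treat $A=\C[t]/(t^k)$. The Chern character factors through negative cyclic homology,
$$\HC^-_0(\ccc/\C)\lra\HC^-_0(\ccc/A)\lra\HH_0(\ccc/A),$$
and by degeneration the middle term injects into $\HP_0(\ccc/A)$. So it is enough that $z$ vanishes in $\HP_0(\ccc/\C)$. It vanishes in $\HP_0(X)=H^{\mathrm{ev}}(X,\C)$. We claim that $\HP(\ccc/\C)\lra\HP(X)$ is an equivalence, which is a form of Goodwillie's theorem.

The Hochschild complex $\HH(A/\C)$ is graded by the weight in $t$. Its part $C_m$ of weight $m$ has finite dimensional homology, in degrees $\geq m/k-1$. We have $C_0=\C$, and the periodic homology of $C_m$ vanishes for $m>0$ \cite{G}. Since $\ccc$ is smooth and proper, $\HH(\ccc/\C)$ is a perfect module over $\HH(A/\C)$. In particular it is homologically bounded below. The weight filtration therefore induces an $S^1$-equivariant filtration on $\HH(\ccc/\C)$, with graded pieces $\HH(X)\otimes C_m$, whose terms become arbitrarily highly connected. Periodic homology commutes with the limit of such a tower, and it vanishes on the pieces with $m>0$. This proves the claim.
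\end{proof}

\subsection{Lifting a hyperbolic chain}\label{parlift}

Fix a hyperbolic chain. As $H^1(X,\ooo_X)=0$, a lift of $L_i$ is unique up to isomorphism if it exists, and its endomorphisms are scalars. So lifts can be patched over fibre products of Artin rings. The deformations to which all $L_i$ lift thus form a closed formal subscheme $Z=\Spf R$ of $\Def(X)$. By (D2) and Propositions \ref{vector} and \ref{relations}(1), its tangent space is $T^{1,1}$. By Theorem \ref{algebraize}, the deformation over $Z$ comes from a smooth and proper dg category $\BBB$ over $R$.

\begin{proposition}\label{smooth}
$Z$ is smooth of dimension $b-3$.
\end{proposition}

\begin{proof}
Consider a local map $R\lra A=\C[t]/(t^k)$. Put $\ccc=\BBB\otimes_RA$, with objects $\LLL_i$. By Proposition \ref{hochschild}, $V=\HH^2(\ccc/A)$ is free of rank $b$.

We have $H^*(X,\ooo_X)=\C[\bar\sigma]/(\bar\sigma^{n+1})$, which lies in even degrees. So $\Ext^2(\LLL_i,\LLL_i)$ is free on one generator $h_i$, and the Serre trace $\theta_i=\tr(h_i^n)$ is a unit of $A$. Define linear forms $o_i:V\lra A$ by $\xi_{\LLL_i}=o_i(\xi)h_i$. Modulo $t$, the form $o_i$ is a nonzero multiple $\ell_i$ of $\langle\tv(L_i),-\rangle$. Three points of a smooth conic are independent, so
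$$V'=\ker o_0\cap\ker o_1\cap\ker o_2$$
is a free summand of rank $b-3$. We claim that every $o_i$ vanishes on $V'$.

Let $I$ be any set of $2n+2$ indices containing $0,1,2$, and let $c_i$ be as in Proposition \ref{relations}(2). By Proposition \ref{hochschild}(2), $\sum_{i\in I}c_i\ch(\LLL_i)=0$. Under \eqref{duality}, an element $\zeta\in\HH^{2n}$ takes the value $\tr(\zeta_E)$ on $\ch(E)$. Taking $\zeta=\xi^n$, we get
\begin{equation}\label{waring}
\sum_{i\in I}c_i\theta_i\,o_i(\xi)^n=0\qquad\text{for all }\xi\in V.
\end{equation}
Put $I'=I\setminus\{0,1,2\}$. Polarizing \eqref{waring} gives
\begin{equation}\label{polar}
\sum_{i\in I'}c_i\theta_i\,o_i(\xi)^{n-1}o_i(\eta)=0\qquad\text{for }\xi\in V,\ \eta\in V'.
\end{equation}
Let $J\subset A$ be the ideal generated by the $o_i(\eta)$ with $i\in I'$ and $\eta\in V'$. Read in $J/tJ$, equation \eqref{polar} is a linear relation between the $2n-1$ polynomials $\ell_i^{n-1}$ with $i\in I'$. By Proposition \ref{relations}(1), these are $2n-1$ distinct points of a rational normal curve of degree $2n-2$ (for $n=1$, a single nonzero constant). So they are linearly independent. Hence all $o_i(\eta)$ lie in $tJ$, and $J=0$. This proves the claim.

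By (D1) and (D2), the module of derivations $\mathrm{Der}(R,A)$ is the common kernel of the $o_i$. So it is free of rank $b-3$. It is the $A$-dual of $\widehat\Omega_R\otimes_RA$, which is generated by $b-3$ elements. Comparing lengths, we see that $\widehat\Omega_R\otimes_RA$ is free. Consequently $\mathrm{Der}(R,A)\lra\mathrm{Der}(R,A/t^{k-1})$ is onto. By the $T^1$-lifting theorem of Ran and Kawamata \cite{Ka}, surjectivity for all $k$ and all maps $R\lra A$ implies that $R$ is a power series ring.
\end{proof}

\begin{proposition}\label{dense}
The subschemes $Z$ attached to the hyperbolic chains in $\Pi$ are Zariski dense in $\Def(X)$, that is, their ideals have zero intersection. The general tangent vector of each $Z$ has nonzero Poisson bracket.
\end{proposition}

\begin{proof}
Let $W$ be the orthogonal complement of $\Pi$ in $H^{1,1}$. For a chain of type $(c,\mu)$, the tangent space of $Z$ is
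$$T^{1,1}=W\oplus\C\big(\alpha+\mu+(\tfrac12q(\mu)-r+\tfrac c2)\beta\big).$$
This gives the second statement. Here $\mu$ runs through a lattice in $\Pi$ and $c$ through an infinite set, so the union of these tangent spaces is Zariski dense in $\tH^{1,1}$. Embed $\Def(X)$ in $\Spf\C[[x_1,\dots,x_b]]$. If a power series vanishes on every $Z$, then by Proposition \ref{smooth} its leading form vanishes on all these tangent spaces. So the series is zero.
\end{proof}

The argument also recovers the known fact that $\Def(X)$ is smooth (compare \cite{KKP}).

\subsection{The generic fibre is not commutative}\label{parnc}

We keep the hyperbolic chain. Call $\xi\in T^{1,1}$ \emph{generic} if every $\Q$-subspace of $\GGG$ whose complexification contains $\bar\sigma\wedge\xi$ also contains $\bar\sigma\wedge T^{1,1}$ in its complexification. This excludes only countably many proper subspaces of $T^{1,1}$.

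Take an arc $R\lra\C[[t]]$ with generic tangent vector $\xi$, and put $\ccc=\BBB\otimes_R\C[[t]]$. Let $K=\bigcup_e\C((t^{1/e}))$. The class $w$ of Proposition \ref{relations}(3) lifts to $\ccc$, since the $L_i$ do. On $\ccc_K$ it still satisfies $\chi(w,w)<0$.

\begin{proposition}\label{unipotent}
If an autoequivalence $U$ of $\ccc_K$ acts unipotently on $\HH_*(\ccc_K)$, then it fixes $\ch(w)$.
\end{proposition}

\begin{proof}
\emph{Step 1: we specialize $U$.} The perfect bimodule $U$ is defined over the fraction field $K'$ of some $A=\C[[t^{1/e}]]$. The kernel of $\Perf(\ccc_A^e)\lra\Perf(\ccc_{K'}^e)$ is generated by $\iota_*\Perf(X\times X)$. The triangle $F[1]\lra\iota^*\iota_*F\lra F$ shows that $\iota_*$ induces isomorphisms on $\Ext^{\leq0}$ between coherent sheaves. Now, if an exact functor from a category with a bounded $t$-structure has this property on the heart and its image generates the target, then $K_{-1}$ of the target vanishes \cite[Theorem 1.3]{BL}. By the localization sequence, there is thus a perfect bimodule $\widetilde U$ over $A$ whose generic fibre has the same class in $K_0$ as $U$.

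The action of $\widetilde U$ on the lattice $\HH_*(\ccc_A/A)\subset\HH_*(\ccc_K)$ is the restriction of $U_*$. Let $u$ be its reduction, acting on $H^{\mathrm{ev}}(X,\C)$. It is unipotent. It is a cohomological Fourier--Mukai transform, so it is defined over $\Q$. The right adjoint of $\widetilde U$ acts as $U_*^{-1}$, and adjoint kernels induce adjoint transforms. So $u$ preserves the Mukai pairing.

\emph{Step 2: $u$ commutes with $\so(T)$.} Let $\kappa\in\HH^2(\ccc/\C[[t]])$ be the Kodaira--Spencer class of $d/dt$. By (D3) it reduces to $\xi$. The derivation $d/dt$ extends to $K$. Cap product with $\kappa$ is the leading term of the Gauss--Manin connection of $\ccc_K$, which is Morita invariant \cite{S}. So it commutes with $U_*$, and $u$ commutes with $\bar\sigma\wedge\xi$.

The centralizer of $u$ in $\GGG$ is a rational subalgebra. Since $\xi$ is generic, its complexification contains $\bar\sigma\wedge T^{1,1}$, and by complex conjugation also $\sigma\wedge T^{1,1}$. These two spaces generate $\so(T_\C)$.

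\emph{Step 3: $u$ is the identity on $\HH_{2n-2}(X)$.} Let $V_k$ be the harmonic tensors in $\mathrm{Sym}^kT$. As $\dim T\geq3$, these are absolutely irreducible and pairwise non-isomorphic. Under $\so(T)\times\so(N)$ we have
$$\SH=\bigoplus_{k=0}^nV_k\otimes\mathrm{Sym}^{n-k}N.$$
The grading of $\HH_*(X)$ is induced by an element of $\so(T_\C)$. Each copy of $V_n$ in $H^{\mathrm{ev}}$ contributes $1$ to $\dim\HH_{2n}(X)$ and $b-3$ to $\dim\HH_{2n-2}(X)$. Each copy of $V_{n-1}$ contributes $1$ to the latter. These two dimensions are $1$ and $b$. Hence $V_n$ and $V_{n-1}\otimes N$ are full isotypic components of $H^{\mathrm{ev}}(X,\Q)$, and the complexification of their sum contains $\HH_{2n-2}(X)$.

By Step 2, $u$ acts on $V_n$ by a scalar, which must be $1$. On $V_{n-1}\otimes N$ it acts as $1\otimes u_N$ for a unipotent $u_N\in\mathrm{GL}(N)$. The Mukai pairing is nondegenerate on this isotypic component. By invariance under $\so(T)\times\so(N)$, it is a multiple of the product of the natural forms. So $u_N$ is an isometry of $N$. If $u_N\neq1$, the image and the kernel of $u_N-1$ have a nonzero rational vector in common, and this vector is isotropic. As $N$ is anisotropic, $u_N=1$.

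\emph{Step 4: $u$ commutes with $\GGG$.} Let $\Omega$ generate the rank one module $\HH_{2n}(\ccc_A/A)$. It is fixed by $U_*$. The map $\eta\mapsto\eta\cap\Omega$ is an isomorphism $\HH^2(\ccc_A/A)\lra\HH_{2n-2}(\ccc_A/A)$, because on $X$ it is contraction with a multiple of $\sigma^n$. The equivalence $U$ induces an automorphism $g$ of $\HH^2(\ccc_K)$ with
\begin{equation}\label{cap}
U_*(\eta\cap x)=g(\eta)\cap U_*x.
\end{equation}
Take $x=\Omega$ and apply Step 3. We see that $g$ preserves $\HH^2(\ccc_A/A)$ and reduces to the identity on $\HH^2(X)$. Now \eqref{cap} shows that $u$ commutes with $\bar\sigma\wedge\tH^{1,1}$. As in Step 2, it commutes with all of $\GGG$.

\emph{Step 5.} The module $\SH$ is absolutely irreducible and occurs once, so the unipotent operator $u$ is the identity on it. Thus $\widetilde Uw-w$ has Mukai vector zero on $X$. By Proposition \ref{hochschild}(2), $U_*\ch(w)=\ch(w)$.
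\end{proof}

\begin{proposition}\label{noncommutative}
$\ccc_K$ is not equivalent to $\Perf(Y,\gamma)$ for any smooth projective $Y$ over $K$ and any $\gamma\in\mathrm{Br}(Y)$.
\end{proposition}

\begin{proof}
Suppose it is. Comparing $\HH^0$ and the Serre functors, we see that $Y$ is connected of dimension $2n$. Choose a field isomorphism $K\cong\C$ and regard $Y$ as a complex variety. Let $U$ be the tensor product with an ample line bundle $M$, of class $h$. Since $[M]-1$ is nilpotent in $K_0(Y)$, the functor $U$ acts unipotently on Hochschild homology. So it fixes $\ch(w)$ by Proposition \ref{unipotent}.

Let $E$ be a nonzero $\gamma$-twisted vector bundle. The functor $-\otimes E^\vee$ to $\Perf(Y)$ commutes with $U$. Hence the class $x=\ch(w\otimes E^\vee)\in H^{\mathrm{ev}}(Y,\R)$ satisfies $e^hx=x$, that is, $hx=0$. By the hard Lefschetz theorem, the components of $x$ of degree less than $2n$ vanish, and its middle component $x_n$ is a real primitive class of type $(n,n)$. Riemann--Roch and the Hodge--Riemann relations give
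$$\chi(w,w)=\int_Y\frac{x^\vee x\,\td(Y)}{\ch(E\otimes E^\vee)}=\frac{(-1)^n}{(\operatorname{rk}E)^2}\int_Yx_n^2\ \geq\ 0.$$
This contradicts $\chi(w,w)<0$.
\end{proof}

\subsection{Algebraic families}\label{parmain}

Together with Proposition \ref{planes}, the next theorem proves Theorem \ref{main2} and Corollary \ref{main3}.

\begin{theorem}\label{theorem}
Let $X$ be a projective hyperk\"ahler manifold with an admissible plane. Then $X$ has hyperbolic chains. The loci $Z$ where they lift are smooth of dimension $b-3$, have general tangent vectors with nonzero Poisson bracket, and are Zariski dense in $\Def(X)$. For each $Z$ there are a smooth connected affine variety $S$, a point $0\in S$, and a smooth and proper dg category $\BBB_S$ over $S$ such that:
\begin{enumerate}
\item the completion of $S$ at $0$ is isomorphic to $Z$, and over it $\BBB_S$ algebraizes the universal algebroid;
\item the Serre functor of $\BBB_S$ is $[2n]$;
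\item the fibre of $\BBB_S$ at a very general point is not equivalent to $\Perf(Y,\gamma)$ for any smooth projective $Y$ and any $\gamma\in\mathrm{Br}(Y)$.
\end{enumerate}
\end{theorem}

\begin{proof}
The statements on the loci $Z$ are Propositions \ref{existence}, \ref{smooth} and \ref{dense}. Fix $Z=\Spf R$, with $R=\C[[y_1,\dots,y_{b-3}]]$ and the dg category $\BBB$ of \S\ref{parlift}.

(1) A smooth and proper dg algebra over a filtered colimit of rings descends to one of these rings \cite{To}, and so do finitely many perfect modules. Hence $\BBB$ is defined, as a smooth and proper dg category, over a finitely generated subalgebra $R_1\subset R$. By Artin approximation \cite{A}, there are an affine \'etale neighbourhood $(S,0)$ of the origin in $\mathbb{A}^{b-3}$ and a map $R_1\lra\ooo(S)$ which agrees with the inclusion modulo $\MMM^2$. Let $\BBB_S$ be the resulting dg category.

Let $\BBB_0$ be the closed fibre, with objects $L_i$. Its deformations as a dg category with these objects are governed by the Hochschild cochains of positive arity, and they have a hull. Since $\Ext^1(L_i,L_i)=0$, the tangent space is the kernel $T^{1,1}$ of $\HH^2(X)\lra\bigoplus_i\Ext^2(L_i,L_i)$. By (D3), the map from $Z$ to the hull is bijective on tangent spaces. As $Z$ is smooth, this map is an isomorphism. So the completion of $\BBB_S$ at $0$ is induced from $\BBB$ by a map $\widehat S_0\lra Z$. That map is again bijective on tangent spaces, hence an isomorphism.

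(2) As in Proposition \ref{hochschild}(1), the Calabi--Yau structure of $X$ extends to a map $\BBB_S[2n]\lra\BBB_S^*$. Its cone has values perfect over $S$ and vanishes at $0$. We shrink $S$ so that it vanishes everywhere.

(3) The variety $S$, the point $0$, the coordinates $y_j$ and $\BBB_S$ are defined over a countable algebraically closed field $k\subset\C$. Consider the arc $y_j=a_jt$, where the $a_j$ are algebraically independent over $k$ and give a generic tangent vector. It defines an embedding $k(S)\subset K$. A point $y\in S(\C)$ outside all proper $k$-subvarieties defines an embedding $k(S)\subset\C$. Both $K$ and $\C$ are algebraically closed, of transcendence degree $2^{\aleph_0}$ over $k(S)$, so they are isomorphic over $k(S)$. Such an isomorphism carries the category $\ccc_K$ of the arc to the fibre at $y$. The result follows from Proposition \ref{noncommutative}.
\end{proof}

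\begin{remark}\label{open}
For large $c$, the space $N$ has signature $(2,1)$. The case of K3 categories suggests that a deformation should already be algebraizable when it keeps a positive definite rational plane in $\tH$ of Hodge type. This would give families with $b-2$ moduli. Line bundles cannot reach them, since a rational plane contains at most two of the vectors $\tv(L)$, which all have square $-2r$ and $\alpha$-coefficient $1$, unless their differences are isotropic. We also do not know whether the categories of Theorem \ref{theorem} embed in derived categories of smooth projective varieties.
\end{remark}

\end{document}
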